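\documentclass[12pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\df}[1]{{\bf #1}}
\newcommand{\rd}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Reaction-diffusion systems without inertial manifolds]{Reaction-diffusion systems without inertial manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

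\begin{document}

\begin{abstract}
We ask whether a dissipative reaction-diffusion system must have an inertial manifold. On a closed manifold, or on a domain with Neumann conditions, we prove that all such systems have one exactly when the spectrum of the Laplacian has arbitrarily large gaps. When the gaps are bounded, as on the three-dimensional torus and cube, we construct a $C^\infty$ \emph{gradient} system of seven equations whose global attractor lies in no finite-dimensional Lipschitz manifold. The construction works for every Lipschitz constant above the classical threshold for existence.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A large part of the theory of dissipative partial differential equations rests on the expectation that their long time behavior involves only finitely many degrees of freedom; see \cite{Hale,Henry,Rob,Temam,Z23}. In a weak sense this is true for many equations, since their attractors have finite fractal dimension. One would like to know more: is the asymptotic dynamics that of an {\it ordinary differential equation} on a finite-dimensional invariant manifold? In this paper we consider the question for the reaction-diffusion system
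\begin{equation}\label{eq:RD}
u_t=\Delta u+f(x,u),\qquad x\in\Omega,\quad u(x,t)\in\R^m .
\end{equation}

Two definitions are needed to make the question precise. Let $\{T(t)\colon t\geqslant0\}$ be a semigroup in a Banach space $X$.

\begin{definition}
The \df{global attractor} is a compact set $\A\subset X$ that satisfies $T(t)\A=\A$ for all $t\geqslant 0$ and attracts every bounded subset of $X$.
\end{definition}

When it exists, $\A$ is the union of the bounded solutions defined for all $t\in\R$, which we call \df{bounded global solutions}.

\begin{definition}\label{def:IM}
A closed set $\mathcal M\subset X$ is an \df{inertial manifold} if:
\begin{itemize}
\item[\bf (i)] $\mathcal M$ is a finite-dimensional Lipschitz manifold, possibly with boundary;
\item[\bf (ii)] $T(t)\mathcal M\subset\mathcal M$ for all $t\geqslant 0$;
\item[\bf (iii)] $\mathcal M$ attracts bounded sets at an exponential rate.
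\end{itemize}
\end{definition}

Item (i) includes graphs of Lipschitz maps over finite-dimensional subspaces. From it we only use that each point of $\mathcal M$ has a neighborhood in $\mathcal M$ that is bi-Lipschitz equivalent to a subset of some $\R^q$. By (iii), an inertial manifold contains $\A$.

The notion goes back to Foias, Sell and Temam \cite{FST}. Inertial manifolds exist when the linear part has a spectral gap larger than twice the Lipschitz constant of the nonlinearity \cite{Mik,Rom94}. For \eqref{eq:RD} in three or more dimensions such gaps are usually not available. Mallet-Paret and Sell \cite{MPS} overcame this for {\it scalar} equations on the three-dimensional cube and torus, by spatial averaging, and the method has been adapted to some special systems, such as the complex Ginzburg-Landau equation \cite{Kos}.

In the opposite direction, the reaction-diffusion examples of \cite{MSS,Rom00,Rom16} exclude only those inertial manifolds that are {\it normally hyperbolic}. Equations with no Lipschitz inertial manifold at all were found by Eden, Kalantarov and Zelik \cite{EKZ}, for abstract {\it nonlocal} nonlinearities, and by Kostianko and Zelik \cite{KZ}, for systems with {\it advection} terms. To our knowledge, it has remained open whether every dissipative system \eqref{eq:RD} has an inertial manifold. We refer to \cite{Z14,Z23} for surveys. The obstacle is that a smooth pointwise nonlinearity can be used to couple two given high Fourier modes only very weakly, and in doing so it also excites other modes.

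We answer the question for closed manifolds and for Neumann conditions. Let $\Gamma(\Omega)\in(0,\infty]$ be the supremum of the gaps in the spectrum of the Laplacian. Our main result, Theorem \ref{thm:main}, says the following.
\begin{quote}
{\it If $2L>\Gamma(\Omega)$, there is a smooth dissipative gradient system \eqref{eq:RD} with $m=7$ and Lipschitz constant at most $L$ whose attractor has no bi-Lipschitz embedding into any $\R^q$. In particular, it has no inertial manifold.}
\end{quote}
For $2L<\Gamma(\Omega)$ an inertial manifold always exists, so the threshold is sharp on every such $\Omega$.

The tool that handles the unwanted modes resembles one used by Bortolan, Cardoso, Carvalho and Pires \cite{BCCP}. They show that connections in a Morse-Smale semigroup survive non-differentiable perturbations, because a connection is an intersection of two Lipschitz graphs with small slopes, and such an intersection is found by a contraction. We use a contraction to {\it create} connections. Infinitely many times, we intersect a family of perturbed solutions with a set of states in which the unwanted slow modes vanish exactly.

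Other ingredients also have precedents. Passing a solution from one mode to the next in order to obtain superexponential decay is the mechanism of \cite{EKZ,KZ}, and it appears earlier in counterexamples to unique continuation such as \cite{Mes}. The use of this decay to place many orthogonal directions at one scale in the attractor is due to \cite{EKZ}. A gradient flow that spirals towards a circle of equilibria is a classical example \cite{PdM}.

Section \ref{sec:setting} fixes the setting and recalls the existence theorem. In Section \ref{sec:switch} we apply Lipschitz transversality to switch modes with an arbitrarily small symmetric potential (Proposition \ref{prop:switch}). Section \ref{sec:ladder} repeats this step and produces a linear equation with a superexponentially decaying solution (Proposition \ref{prop:ladder}). In Section \ref{sec:grad} this equation is placed inside an autonomous gradient system (Proposition \ref{prop:real}). Section \ref{sec:main} contains the main theorem, and Section \ref{sec:ex} applies it to the torus and the cube, including a nonlinearity that does not depend on $x$. Two routine estimates are left to Appendix \ref{app}.

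\section{Reaction-diffusion systems and spectral gaps}\label{sec:setting}

Throughout the paper $\Omega$ is connected and is one of the following: a closed Riemannian manifold, a bounded smooth domain in $\R^d$, or a rectangular box. In the last two cases we impose Neumann conditions. Let $A=-\Delta$ in $L^2(\Omega)$, acting componentwise on vector functions. Its {\it distinct} eigenvalues are $0=\mu_0<\mu_1<\cdots$, and
$$
\Gamma(\Omega)=\sup_{j\geqslant0}(\mu_{j+1}-\mu_j).
$$
For each $j$ fix a real eigenfunction $e_j$ for $\mu_j$ with $\|e_j\|=1$, where $\|\cdot\|$ is the $L^2$ norm. The function $e_0$ is constant. For $\beta\geqslant 0$ let $X^\beta=D(A^{\beta/2})$, with $\|u\|_\beta=\|(1+A)^{\beta/2}u\|$. We use two standard facts.
\begin{itemize}
\item[\bf (E1)] Each $C^k(\overline\Omega)$ norm is dominated by some $X^\beta$ norm. For integer $k$, multiplication by $W\in C_c^\infty(\Omega)$ is bounded on $X^k$, with norm at most $C_k\|W\|_{C^{k+1}}$.
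\item[\bf (E2)] A nonzero finite linear combination of eigenfunctions does not vanish on any nonempty open set.
\end{itemize}
The first is elliptic regularity, after even reflection in the case of a box. For the second, apply a polynomial in $\Delta$ to isolate one eigenvalue and use unique continuation \cite{Aro}.

\begin{definition}
We denote by $\mathfrak F_m(L)$ the set of $f\in C^\infty(\overline\Omega\times\R^m,\R^m)$ such that:
\begin{itemize}
\item[\bf (i)] $|f(x,u)-f(x,u')|\leqslant L|u-u'|$ for all $x,u,u'$;
\item[\bf (ii)] $f$ is \df{dissipative}, in the sense that $f(x,u)+\kappa u$ is bounded for some $\kappa>0$.
\end{itemize}
The system \eqref{eq:RD} is a \df{gradient system} if $f=\nabla_uF$ for a real function $F$.
\end{definition}

For $f\in\mathfrak F_m(L)$, the Nemytskii operator of $f$ is Lipschitz in $L^2(\Omega,\R^m)$ with constant $L$, and \eqref{eq:RD} generates a semigroup in this space with a global attractor $\A$; see \cite{Hale,Henry}. The following existence result is due to Miklav\v{c}i\v{c} \cite{Mik} and Romanov \cite{Rom94}; see also \cite{Z14}.

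\begin{theorem}\label{thm:gap}
Let $A'$ be a positive self-adjoint operator with compact inverse in a Hilbert space $H$, and let $g\colon H\to H$ have Lipschitz constant $L'$. If two consecutive eigenvalues of $A'$ differ by more than $2L'$, then $u_t+A'u=g(u)$ has an inertial manifold, which is a Lipschitz graph over a finite-dimensional spectral subspace.
\end{theorem}

\section{Lipschitz transversality and switching of modes}\label{sec:switch}

The aim of this section is to cancel finitely many modes of a solution exactly, while giving a small nonzero amplitude to a new one. We begin with an intersection principle, similar to that of \cite[Section 7]{BCCP}, in the form that we need.

\begin{lemma}\label{lem:graphs}
Let $X_1,X_2$ be Banach spaces and let $D$ be the closed ball of radius $\delta$ about $0$ in $X_1$. Let $\theta_1\colon D\to X_2$ and $\theta_2\colon X_2\to X_1$ satisfy
$$
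\Lip(\theta_1)\Lip(\theta_2)\leqslant\tfrac12\quad\hbox{and}\quad\|\theta_2(\theta_1(0))\|\leqslant\tfrac\delta2 .
$$
Then the graphs $\{(c,\theta_1(c))\colon c\in D\}$ and $\{(\theta_2(z),z)\colon z\in X_2\}$ intersect.
\end{lemma}
\begin{proof}
The map $\theta_2\circ\theta_1$ is a contraction of $D$ into itself. If $c$ is its fixed point, then $(c,\theta_1(c))$ is on both graphs.
\end{proof}

Fix $\ell>0$ and work in $H=L^2(\Omega,\R^2)$. Let $J=\operatorname{diag}(1,-1)$, and let $\nn_j=(1,0)$ for even $j$ and $\nn_j=(0,1)$ for odd $j$. Put
$$
E_j=e_j\nn_j,\qquad B_j=-A+(-1)^j\ell J,\qquad \omega_j=\ell-\mu_j ,
$$
so that $B_jE_j=\omega_jE_j$. Let $Y_j\subset H$ be the sum of the eigenspaces of $A$ with eigenvalue at most $\mu_{j+1}$, and let $P_j$ be the orthogonal projection onto $Y_j$. The space $Y_j$ is finite-dimensional and contains $E_j$ and $E_{j+1}$, and $P_j$ commutes with $A$ and $J$.

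\begin{proposition}\label{prop:switch}
For each $j\geqslant0$ there exist $K_j,\eta_j^*>0$ with the following property. Given $0<\eta\leqslant\eta_j^*$ and $r\in H$ with $\|r\|\leqslant\eta$, there is a smooth function $W(x,t)$, with values in the symmetric $2\times2$ matrices and compact support in $\Omega\times(0,1)$, such that:
\begin{itemize}
\item[\bf (a)] $\|W\|_{C^{j+2}}\leqslant K_j\eta$;
\item[\bf (b)] the solution of $\xi_t=B_j\xi+W\xi$, $\xi(0)=E_j+r$, satisfies
$$
P_j\xi(1)=e^{\omega_j}E_j+\eta E_{j+1}.
$$
\end{itemize}
\end{proposition}
\begin{proof}
We omit the index $j$ in $B,P,Y,E,\omega,\nn$. Constants $C$ may depend on $j$.

{\bf \underline{Step 1.}} We construct a family of potentials parametrized by $Y$. For $\mathbf z\in\R^2$, the matrix
$$
M(\mathbf z)=\mathbf z\otimes\nn+\nn\otimes\mathbf z-(\mathbf z\cdot\nn)\,\nn\otimes\nn
$$
is symmetric, is linear in $\mathbf z$, and satisfies $M(\mathbf z)\nn=\mathbf z$. Fix a nonzero $\psi\geqslant0$ in $C_c^\infty(\Omega\times(0,1))$. For $z\in Y$ set
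$$
\widetilde W_z(x,t)=\psi(x,t)\,e_j(x)\,M\big((e^{(1-t)B}z)(x)\big),\qquad
\Lambda z=P\int_0^1e^{(1-t)B}\widetilde W_z(t)\,e^{\omega t}E\,dt .
$$
Since $B$ is self-adjoint,
$$
\langle\Lambda z,z\rangle=\int_0^1\!\!\int_\Omega e^{\omega t}\,\psi\,e_j^2\,\big|e^{(1-t)B}z\big|^2\,dx\,dt .
$$
By (E2) this is positive for $z\neq0$. Hence $\Lambda\colon Y\to Y$ is invertible. For $c\in Y$ put $W_c=\widetilde W_{\Lambda^{-1}c}$. Then $W_c$ is linear in $c$, $\|W_c\|_{C^{j+2}}\leqslant C\|c\|$, and
\begin{equation}\label{eq:lin}
P\int_0^1e^{(1-t)B}W_c(t)\,e^{\omega t}E\,dt=c .
\end{equation}

{\bf \underline{Step 2.}} We show that the effect of $W_c$ is Lipschitz close to \eqref{eq:lin}. Let $\xi_c$ solve $\xi_t=B\xi+W_c\xi$ with $\xi(0)=E+r$. The variation of constants formula and \eqref{eq:lin} give
\begin{equation}\label{eq:end}
P\xi_c(1)=e^\omega E+Pe^Br+c+P\theta_1(c),
\end{equation}
where
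$$
\theta_1(c)=\int_0^1e^{(1-t)B}W_c(t)\big[\xi_c(t)-e^{\omega t}E\big]\,dt .
$$
For $\|r\|,\|c\|,\|c'\|\leqslant1$ and $t\in[0,1]$, Gronwall's inequality yields
$$
\|\xi_c(t)-e^{\omega t}E\|\leqslant C(\|r\|+\|c\|),\qquad \|\xi_c(t)-\xi_{c'}(t)\|\leqslant C\|c-c'\| .
$$
In $\theta_1(c)-\theta_1(c')$, the operator $e^{(1-t)B}$ is applied to $W_{c-c'}[\xi_c-e^{\omega t}E]+W_{c'}[\xi_c-\xi_{c'}]$. Therefore
\begin{equation}\label{eq:lip}
\theta_1(0)=0,\qquad\|\theta_1(c)-\theta_1(c')\|\leqslant C(\|r\|+\|c\|+\|c'\|)\,\|c-c'\| .
\end{equation}

{\bf \underline{Step 3.}} We intersect with the target. Define $\theta_2\colon H\to Y$ by
$$
\theta_2(z)=\eta E_{j+1}-Pe^Br-Pz ,
$$
and let $\delta=2(1+e^\ell)\eta$. Then $\Lip(\theta_2)\leqslant1$, and $\|\theta_2(0)\|\leqslant\delta/2$ because $\|e^B\|\leqslant e^\ell$. If $\eta$ is small, then $\delta\leqslant 1$ and \eqref{eq:lip} gives $\Lip(\theta_1)\leqslant\frac12$ on the ball of radius $\delta$ in $Y$. By Lemma \ref{lem:graphs} there is $c$ in this ball with $c=\theta_2(\theta_1(c))$. For $W=W_c$, item (b) follows from \eqref{eq:end} and item (a) from $\|c\|\leqslant\delta$.
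\end{proof}

The constants $K_j$ may grow arbitrarily fast with $j$. This will do no harm, because we will be able to choose $\eta$ after $K_j$ is known.

\section{Solutions with superexponential decay}\label{sec:ladder}

From now on we assume that $\Gamma(\Omega)<2\ell$. Then a diagonal term $\pm\ell J$ is strong enough to make $E_{j+1}$ grow relative to $E_j$. We alternate the sign of this term, and apply Proposition \ref{prop:switch} once between consecutive changes of sign.

The sign will be determined by a point moving slowly along the spiral
$$
\gamma(s)=(1+e^{-s})e^{\ii s}\in\C=\R^2 .
$$
Fix a smooth $2\pi$-periodic function $\alpha$ with $|\alpha|\leqslant1$, $\alpha=1$ on $[-1,1]$ and $\alpha=-1$ on $[\pi-1,\pi+1]$. Fix also a smooth $\varpi\colon\R\to[0,1]$, supported in $[\frac12,3]$ and equal to $1$ on $[1,2]$. Define
$$
a(y)=\ell\,\alpha(\arg y)\,\varpi(|y|),\qquad y\in\R^2 .
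$$
Then $a$ vanishes near $\gamma(s)$ for $s\leqslant-1$, and
\begin{equation}\label{eq:sign}
a(\gamma(s))=(-1)^j\ell\quad\hbox{if } s\geqslant0 \hbox{ and } |s-j\pi|\leqslant1 .
\end{equation}

\begin{definition}
A smooth function $g(x,s)$ on $\overline\Omega\times\R$, with values in a finite-dimensional space, is \df{rapidly decreasing} if for every integer $k\geqslant 0$
$$
\rd{g}_k=\sup\big\{e^{ks}|D^ig(x,s)|\colon x\in\overline\Omega,\ s\geqslant-4,\ 0\leqslant i\leqslant k\big\}<\infty .
$$
\end{definition}

\begin{proposition}\label{prop:ladder}
There is a constant $C_0$ such that the following holds for each $\kappa\in(0,1)$. There exist rapidly decreasing functions $\sigma(s)$ and $W(x,s)$ such that:
\begin{itemize}
\item[\bf (a)] $\sigma=0$ for $s\leqslant-3$, and $0<\sigma\leqslant1$ for $s>-3$;
\item[\bf (b)] $W$ is a symmetric $2\times2$ matrix and vanishes for $s\leqslant0$;
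\item[\bf (c)] $\rd{\sigma}_2+\rd{W}_2\leqslant C_0\kappa$.
\end{itemize}
Moreover, let $s(t)$ solve $\dot s=\sigma(s)$, $s(0)=0$, and let $t(s)$, $s>-3$, be its inverse. Then the equation
\begin{equation}\label{eq:xi}
\xi_t=\Delta\xi+\big[a(\gamma(s(t)))J+W(x,s(t))\big]\xi,\qquad t\in\R,
\end{equation}
has a smooth solution $\xi$, with $\xi(t)\neq0$ for all $t$, such that:
\begin{itemize}
\item[\bf (d)] $\xi(x,t)$ equals a constant vector $\xi_-$ when $s(t)\leqslant-1$;
\item[\bf (e)] $e^{\lambda t}\|\xi(t)\|_\beta\to0$ as $t\to\infty$, for all $\lambda,\beta\geqslant0$;
\item[\bf (f)] $\tilde\xi(x,s)=\xi(x,t(s))$, extended by $\xi_-$ to $s\leqslant-3$, is rapidly decreasing.
\end{itemize}
\end{proposition}
\begin{proof}
{\bf \underline{Step 1.}} We describe $\sigma$ and $W$. They will be determined by numbers $\sigma_0\geqslant\sigma_1\geqslant\cdots>0$ and by symmetric potentials $W_j$, compactly supported in $\Omega\times(0,1)$, with
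\begin{equation}\label{eq:small}
\sigma_j\leqslant\kappa e^{-j^2},\qquad\|W_j\|_{C^{j+2}}\leqslant\sigma_j^{j+3}.
\end{equation}
For $s\leqslant0$, let $\sigma$ be $\sigma_0$ times a fixed nondecreasing smooth function that vanishes exactly on $(-\infty,-3]$ and equals $1$ on $[-2,\infty)$. Let $\sigma=\sigma_j$ on $[j\pi-\frac12,(j+1)\pi-1]$. On $[(j+1)\pi-1,(j+1)\pi-\frac12]$, pass from $\sigma_j$ to $\sigma_{j+1}$ by a convex combination, using translates of one fixed smooth cutoff function. Finally put
$$
W(x,s)=W_j\big(x,(s-j\pi)/\sigma_j\big)\quad\hbox{for } s\in[j\pi,j\pi+\sigma_j],
$$
and $W=0$ elsewhere.

On $[j\pi,(j+1)\pi]$, the derivatives of $W$ of order at most $j+2$ are bounded by $\sigma_j$, and the $k$-th derivative of $\sigma$ is bounded by $C_k\sigma_j$. So \eqref{eq:small} implies that $\sigma$ and $W$ are rapidly decreasing and satisfy (a)--(c).

Let $t_j=t(j\pi)$. By \eqref{eq:sign}, on $[t_j,t_j+1]$ equation \eqref{eq:xi} reads
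$$
\xi_t=B_j\xi+W_j(\cdot,t-t_j)\xi .
$$
Outside these intervals $W=0$. There the equation is diagonal in any orthonormal basis of $H$ formed by common eigenvectors of $A$ and $J$.

{\bf \underline{Step 2.}} We choose $\sigma_j$ and $W_j$ inductively, so that
\begin{equation}\label{eq:ind}
P_j\xi(t_j+1)=b_jE_j+b_j'E_{j+1}\quad\hbox{with } b_j'\neq0 .
\end{equation}
Take $\sigma_0=\kappa$. For $t\leqslant0$ let $\xi(t)=\exp\big(\int_0^ta(\gamma(s(\tau)))\,d\tau\big)E_0$. This solves \eqref{eq:xi} and satisfies (d). Proposition \ref{prop:switch}, with $r=0$ and $\eta$ small, provides $W_0$ satisfying \eqref{eq:small} and \eqref{eq:ind}.

Suppose that the choices have been made up to the index $j$. They determine the time $t_j'=t((j+1)\pi-1)>t_j+1$ and the solution up to that time. The equation is diagonal on $[t_j+1,t_j']$, so \eqref{eq:ind} gives
$$
\xi(t_j')=b\,(E_{j+1}+z),\qquad b\neq0,\quad z=b''E_j+q,\quad P_jq=0 .
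$$
On $[t_j',t_{j+1}]$ the equation is $\xi_t=B_{j+1}\xi$. The operator $B_{j+1}$ has the eigenvalue $\ell-\mu_{j+1}$ on $E_{j+1}$ and the eigenvalue $-\ell-\mu_j$ on $E_j$. On $\ker P_j$ its spectrum is bounded above by $\ell-\mu_{j+2}$. Put
$$
\delta_j=\min\{2\ell-(\mu_{j+1}-\mu_j),\ \mu_{j+2}-\mu_{j+1}\},
$$
which is positive because $\Gamma(\Omega)<2\ell$. Since $t_{j+1}-t_j'\geqslant1/(2\sigma_{j+1})$, the vector $\xi(t_{j+1})$ is a nonzero multiple of $E_{j+1}+r$, where
$$
\|r\|\leqslant\eta:=(1+\|z\|)\,e^{-\delta_j/(2\sigma_{j+1})}.
$$
The vector $z$ does not depend on $\sigma_{j+1}$, so $\eta$ tends to zero faster than every power of $\sigma_{j+1}$. Hence we may choose $\sigma_{j+1}\leqslant\min\{\sigma_j,\kappa e^{-(j+1)^2}\}$ so small that
$$
\eta\leqslant\eta^*_{j+1}\quad\hbox{and}\quad K_{j+1}\eta\leqslant\sigma_{j+1}^{j+4}.
$$
Proposition \ref{prop:switch} now provides $W_{j+1}$ satisfying \eqref{eq:small} and \eqref{eq:ind}. This completes the induction. By \eqref{eq:ind} and forward uniqueness, $\xi(t)\neq0$ for every $t$.

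{\bf \underline{Step 3.}} We estimate the decay. For $t\in[t_j+1,t_{j+1}]$, the function $\xi(t)$ is orthogonal to all eigenfunctions with eigenvalue smaller than $\mu_j$. So on this interval
$$
\tfrac{d}{dt}\log\|\xi(t)\|\leqslant\ell-\mu_j .
$$
On $[t_j,t_j+1]$ the same derivative is bounded above independently of $j$. Since $t_{j+1}-t_j\geqslant\pi$ and $\mu_j\to\infty$, we obtain (e) for $\beta=0$. The remaining cases of (e), and item (f), follow by parabolic smoothing; see Section \ref{app:smooth}.
\end{proof}

\section{Realization by an autonomous gradient system}\label{sec:grad}

In this section the point $\gamma(s(t))$ becomes part of the solution. The unknown is
$$
u=(y,v,w)\in\R^2\times\C^2\times\R=\R^7 .
$$
The component $y$ follows the spiral, and $v$ is a complex multiple of $\xi$. The component $w$ stores one eigenfunction, which depends on the complex phase of $v$. We regard $\C^2$ as a real Euclidean space.

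We first extend functions off the spiral. The map
$$
\Theta(s,\nu)=\big(1+e^{-s}(1+\nu)\big)e^{\ii s},\qquad s\in\R,\quad|\nu|<\tfrac12,
$$
is a diffeomorphism onto an open set $\mathcal T\subset\R^2$, and $\Theta(s,0)=\gamma(s)$. For $y\in\mathcal T$, let $S(y)$ be the coordinate $s$ of $\Theta^{-1}(y)$. The following lemma is proved in Section \ref{app:ext}.

\begin{lemma}\label{lem:ext}
There is a linear map $g\mapsto\widehat g$, from rapidly decreasing functions to $C^\infty(\overline\Omega\times\R^2)$ and acting entrywise, such that:
\begin{itemize}
\item[\bf (a)] $\widehat g(x,y)=g(x,S(y))$ for $y$ near $\gamma(s)$, whenever $s\geqslant-3$;
\item[\bf (b)] $\widehat g$ is supported in a fixed compact set, and $\|\widehat g\|_{C^k}\leqslant C_k\rd{g}_k$ for all $k$.
\end{itemize}
\end{lemma}

Fix a smooth function $\zeta\colon\R\to[0,1]$ with $\zeta=0$ for $s\leqslant-2$ and $\zeta=1$ for $s\geqslant-\frac32$.

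\begin{proposition}\label{prop:real}
Assume that $\Gamma(\Omega)<2L$, and let $\varphi_1,\varphi_2,\ldots$ be real eigenfunctions of $A$, with eigenvalues $\lambda_1,\lambda_2,\ldots$. There exist $s(t)$ and $\xi$ as in Proposition \ref{prop:ladder}, a number $\rho\in(0,1]$, and numbers $\bar b_k>0$ with the following property. For every choice of $b_k\in[0,\bar b_k]$ there is $F\in C^\infty(\overline\Omega\times\R^7)$, with $f=\nabla_uF\in\mathfrak F_7(L)$, such that
\begin{align*}
U_k(t)&=\big(\gamma(s(t)),\ \rho e^{\ii/k}\xi(t),\ b_k\,\zeta(s(t))\,e^{-\lambda_kt}\varphi_k\big),\qquad k\geqslant1,\\
U^\pm(t)&=\big(\gamma(s(t)),\ \pm\ii\rho\,\xi(t),\ 0\big)
\end{align*}
are bounded global solutions of \eqref{eq:RD}.
\end{proposition}
\begin{proof}
Choose $\ell$ with $\Gamma(\Omega)/2<\ell<L$, and put $\epsilon=(L-\ell)/4$. Apply Proposition \ref{prop:ladder} with a small $\kappa$. All smallness requirements on $\kappa$ below involve only constants that do not depend on $\kappa$. The potential will be
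$$
F=Q+\Psi+\sum_{k\geqslant1}G_k-\kappa\Phi .
$$

{\bf \underline{Step 1.}} The term $Q$ produces equation \eqref{eq:xi}. Let
$$
V(x,y)=a(y)J+\widehat W(x,y).
$$
This is a real symmetric matrix, and $|V|\leqslant\ell+\epsilon/2$ if $\kappa$ is small. Let $\chi\colon\R\to[0,1]$ be smooth, with $\chi=1$ on $(-\infty,-2]$ and $\chi=0$ on $[-1,\infty)$. For $R\geqslant1$ put $\chi_R(v)=\chi(R^{-1}\log|v|)$, with $\chi_R(0)=1$, and
$$
Q(x,y,v)=\tfrac12\chi_R(v)\,\langle V(x,y)v,v\rangle .
$$
We have $|D^i\chi_R(v)|\leqslant C/(R|v|^i)$ for $i=1,2$, and $|v|\leqslant e^{-R}$ on the support of $\chi_R$. So the Hessian of $Q$ in $(y,v)$ differs by $O(1/R)$ from the matrix whose only nonzero block is $\chi_RV$, in the variables $v$. Fix $R$ so large that $|D_u^2Q|\leqslant\ell+\epsilon$.

Take $\rho\in(0,1]$ with $\rho\sup|\xi|<e^{-2R}$. Then, at the points $y=\gamma(s)$, $v=\rho e^{\ii\vartheta}\tilde\xi(x,s)$ with $s>-3$,
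\begin{equation}\label{eq:Q}
\nabla_vQ=\big[a(\gamma(s))J+W(x,s)\big]v,\qquad\nabla_yQ=\rho^2p_1(x,s),
\end{equation}
where
$$
p_1(x,s)=\tfrac12\nabla_y\big\langle V(x,y)\tilde\xi(x,s),\tilde\xi(x,s)\big\rangle\Big|_{y=\gamma(s)} .
$$
Note that $p_1$ does not depend on the phase $\vartheta$. It is rapidly decreasing, by item (f) of Proposition \ref{prop:ladder}.

{\bf \underline{Step 2.}} The term $\Psi$ moves $y$ along the spiral and cancels $\rho^2p_1$. Put
$$
p=\sigma\gamma'-\rho^2p_1,\qquad h(x,s)=-\int_s^\infty p(x,s')\cdot\gamma'(s')\,ds',\qquad g=h-p\cdot\gamma .
$$
These functions are rapidly decreasing. Define
$$
\Psi(x,y)=\widehat g(x,y)+\widehat p(x,y)\cdot y .
$$
Near $\gamma(s)$, $s>-3$, we have $\Psi=h(x,S)+p(x,S)\cdot(y-\gamma(S))$ with $S=S(y)$. Since $h_s=p\cdot\gamma'$,
\begin{equation}\label{eq:Psi}
\nabla_y\Psi(x,\gamma(s))=p+(h_s-p\cdot\gamma')\nabla S=\sigma(s)\gamma'(s)-\rho^2p_1(x,s).
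\end{equation}
Moreover $\|\Psi\|_{C^2}\leqslant C\rd{p}_2\leqslant C'(\kappa+\rho^2\rd{p_1}_2)$, with $C'$ independent of $\kappa$ and $\rho$. So $|D_u^2\Psi|\leqslant\epsilon$ if $\kappa$ is small and $\rho$ is then reduced.

{\bf \underline{Step 3.}} The term $G_k$ produces the last component of $U_k$. As a function of $s>-3$, that component is
$$
w_k(x,s)=b_k\zeta(s)e^{-\lambda_kt(s)}\varphi_k(x),
$$
and we extend it by zero to $s\leqslant-3$. Along $s=s(t)$ it satisfies $\partial_tw_k-\Delta w_k=g_k$, where
$$
g_k(x,s)=b_k\zeta'(s)\sigma(s)e^{-\lambda_kt(s)}\varphi_k(x)
$$
is supported in $-2\leqslant s\leqslant-\frac32$. Put
$$
h_k=-\int_s^\infty g_k\,\partial_sw_k\,ds',\qquad m_k=h_k-g_kw_k .
$$
Both functions vanish for $s\geqslant-\frac32$.

The points $\rho e^{\ii/k}\xi_-$, $k\geqslant1$, and $\pm\ii\rho\xi_-$ are distinct, and each is isolated from the others. Choose $\chi^{(k)}\in C_c^\infty(\C^2)$ that equals $1$ near $\rho e^{\ii/k}\xi_-$ and vanishes near all the other points. Choose $\chi_*\in C_c^\infty(\R)$ that equals $1$ on $[-2,2]$. Define
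$$
G_k(x,y,v,w)=\chi^{(k)}(v)\,\chi_*(w)\,\big[\widehat{m_k}(x,y)+w\,\widehat{g_k}(x,y)\big].
$$
There is $\bar b_k>0$ such that $|w_k|\leqslant1$ and $\|G_k\|_{C^{k+2}}\leqslant2^{-k}\epsilon$ whenever $0\leqslant b_k\leqslant\bar b_k$. Then $\sum G_k$ converges in every $C^n$, and its Hessian is bounded by $\epsilon$.

For $s>-\frac32$, the function $G_k$ vanishes when $y$ is near $\gamma(s)$. For $s(t)\leqslant-\frac32$ we have $\xi(t)=\xi_-$. Hence $\nabla_uG_k=0$ along $U^\pm$ and along $U_{k'}$ for $k'\neq k$. Near the points $U_k(x,t)$ with $s(t)\leqslant-\frac32$ we have $G_k=h_k(x,S)+g_k(x,S)(w-w_k(x,S))$. So along the whole of $U_k$,
\begin{equation}\label{eq:G}
\nabla_yG_k=(\partial_sh_k-g_k\,\partial_sw_k)\nabla S=0,\qquad\nabla_vG_k=0,\qquad\partial_wG_k=g_k .
\end{equation}

{\bf \underline{Step 4.}} The term $\Phi$ gives dissipativity. Fix, independently of $\kappa$, a function $\Phi\in C^\infty(\R^7)$ with $\Phi=0$ for $|u|\leqslant30$ and $\Phi=|u|^2/2$ for $|u|\geqslant40$. If $\kappa$ is small, then $\kappa|D^2\Phi|\leqslant\epsilon$.

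Altogether, $|D_u^2F|\leqslant\ell+4\epsilon=L$. The function $f+\kappa u$ is bounded, together with its first derivatives in $(x,u)$. Thus $f\in\mathfrak F_7(L)$.

The functions $U_k$ and $U^\pm$ satisfy the boundary conditions, and their modulus is at most $3+e^3<30$. So $\Phi$ does not act on them. Their $y$-component is constant in $x$, and it satisfies its equation by \eqref{eq:Q}, \eqref{eq:Psi} and \eqref{eq:G}. The $v$-equation follows from \eqref{eq:xi}, \eqref{eq:Q} and \eqref{eq:G}, and the $w$-equation from \eqref{eq:G}.
\end{proof}

\section{Non-existence of inertial manifolds}\label{sec:main}

We now have what is needed for the main theorem. The $v$-component, which distinguished the solutions $U_k$ in the past, decays faster than any eigenfunction. At late times these solutions therefore differ essentially by their $w$-components, and these can be chosen orthogonal.

\begin{theorem}\label{thm:main}
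Let $\Omega$ be as in Section \ref{sec:setting} and let $L>0$.
\begin{itemize}
\item[\bf (a)] If $2L<\Gamma(\Omega)$, then \eqref{eq:RD} has an inertial manifold for every $m$ and every $f\in\mathfrak F_m(L)$.
\item[\bf (b)] If $2L>\Gamma(\Omega)$, then there is a gradient system \eqref{eq:RD}, with $f\in\mathfrak F_7(L)$, whose global attractor $\A$ has the following properties.
\begin{itemize}
\item[\bf 1.] There are two distinct solutions $U^\pm$ in $\A$ such that $e^{\lambda t}\|U^+(t)-U^-(t)\|\to0$ as $t\to\infty$, for every $\lambda>0$.
\item[\bf 2.] There is a constant function $u_*\in\A$ such that, for every $\beta\geqslant0$, no neighborhood of $u_*$ in $(\A\cap X^\beta,\|\cdot\|_\beta)$ has a bi-Lipschitz embedding into a Euclidean space.
\end{itemize}
In particular, $\A$ is not contained in any finite-dimensional Lipschitz manifold of $L^2$, or of any $X^\beta$, and the system has no inertial manifold.
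\end{itemize}
\end{theorem}
\begin{proof}
Item (a) is Theorem \ref{thm:gap}, applied to $A+\varepsilon$ and $f+\varepsilon u$ with a small $\varepsilon>0$. We prove (b).

Since the gaps are bounded, for each $N\geqslant 1$ there is $n_N$ with
\begin{equation}\label{eq:window}
1+\mu_{n_N+N}\leqslant2(1+\mu_{n_N+1}).
\end{equation}
Split the positive integers into consecutive blocks $I_1,I_2,\ldots$, where $I_N$ has $N$ elements. Let the functions $\varphi_k$, $k\in I_N$, be $e_{n_N+1},\ldots,e_{n_N+N}$, and write $\Lambda_N=\mu_{n_N+N}$. Take $\xi$, $\rho$ and $\bar b_k$ from Proposition \ref{prop:real}, and let $d_N=\min_{k\in I_N}\bar b_k$.

By item (e) of Proposition \ref{prop:ladder}, we can choose a time $\tau_N$ with $s(\tau_N)\in2\pi\Z$ and $s(\tau_N)\geqslant N$, so large that $r_N=d_Ne^{-\Lambda_N\tau_N}$ satisfies
\begin{equation}\label{eq:tau}
\|\xi(\tau_N)\|_N\leqslant r_N\quad\hbox{and}\quad r_N(1+\Lambda_N)^N\leqslant1/N .
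\end{equation}
For $k\in I_N$ put $b_k=r_Ne^{\lambda_k\tau_N}$. Then $b_k\leqslant d_N\leqslant\bar b_k$. Let $F$ be the potential given by Proposition \ref{prop:real} for this choice. The solutions $U_k$ and $U^\pm$ lie in $\A$. Since $U^+-U^-=(0,2\ii\rho\xi,0)$, property 1 holds.

Consider the set $\Sigma_N\subset\A$ formed by the $N$ points
$$
U_k(\tau_N)=\big(\gamma(s(\tau_N)),\ \rho e^{\ii/k}\xi(\tau_N),\ r_N\varphi_k\big),\qquad k\in I_N .
$$
By \eqref{eq:tau}, the sets $\Sigma_N$ converge in every $X^\beta$ to the constant function $u_*$ with $y=1$, $v=0$, $w=0$. In particular $u_*\in\A$.

Fix $\beta\geqslant0$ and let $N\geqslant\beta$. Put $r=r_N(1+\mu_{n_N+1})^{\beta/2}\geqslant r_N$. The $\varphi_k$, $k\in I_N$, are orthogonal in $X^\beta$. So \eqref{eq:window} and \eqref{eq:tau} give, for distinct $k,k'\in I_N$,
$$
2r^2\leqslant\|U_k(\tau_N)-U_{k'}(\tau_N)\|_\beta^2\leqslant(2^{\beta+1}+4)\,r^2 .
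$$
Thus any two nonzero distances in $\Sigma_N$ have ratio at most $C_\beta=(2^\beta+2)^{1/2}$.

Suppose that a neighborhood of $u_*$ in $\A\cap X^\beta$ has an embedding into $\R^q$ such that the product of the Lipschitz constants of the map and of its inverse is $D<\infty$. For large $N$ this neighborhood contains $\Sigma_N$. The image of $\Sigma_N$ consists of $N$ points with some minimal distance $d>0$ and diameter at most $DC_\beta d$. The open balls of radius $d/2$ about these points are disjoint, and a comparison of volumes gives $N\leqslant(2DC_\beta+1)^q$. This is false for large $N$, and property 2 follows.

A finite-dimensional Lipschitz manifold containing $\A$ would provide such an embedding through a chart at $u_*$. This proves the last assertion.
\end{proof}

\begin{corollary}\label{cor:iff}
The system \eqref{eq:RD} has an inertial manifold for all $m$, all $L$ and all $f\in\mathfrak F_m(L)$ if and only if $\Gamma(\Omega)=\infty$. The same equivalence holds if only gradient systems are considered.
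\end{corollary}

\begin{remark}
Property 2 also excludes the usual weaker forms of finite-dimensional reduction. No bounded linear projection of finite rank has a Lipschitz inverse on the image of $\A$. The dynamics on $\A$ is not conjugate, by a bi-Lipschitz map, to that of an ordinary differential equation on an invariant subset of $\R^q$.
\end{remark}

\section{Example}\label{sec:ex}

Let $\Omega$ be the torus $\T^3=(\R/2\pi\Z)^3$, or the cube $(0,\pi)^3$ with Neumann conditions. The eigenvalues of $A$ are the sums of three squares, that is, the nonnegative integers not of the form $4^i(8n+7)$. Every positive integer congruent to $1$ or $2$ modulo $4$ is an eigenvalue, while $111$ and $112$ are not. Hence $\Gamma(\Omega)=3$.

By Theorem \ref{thm:main}, every system with $L<3/2$ has an inertial manifold, and for each $L>3/2$ there is a gradient system with none. The theorem of Mallet-Paret and Sell \cite{MPS} for scalar equations on these domains therefore does not extend to systems, even of gradient type. On the corresponding tori and cubes of dimension $d\geqslant4$, every nonnegative integer is an eigenvalue and the threshold is $L=1/2$.

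On the torus, the dependence on $x$ can be removed if we add equations and give up the gradient structure.

\begin{proposition}
There is a smooth, globally Lipschitz and dissipative map $\mathbf f\colon\R^{13}\to\R^{13}$ such that the system $\mathbf u_t=\Delta\mathbf u+\mathbf f(\mathbf u)$ on $\T^3$ has no inertial manifold.
\end{proposition}
\begin{proof}
Let $f$ and $\kappa$ be as in the proof of Theorem \ref{thm:main}(b). Recall that $f+\kappa u$ is bounded together with its first derivatives. The map $Z(x)=(e^{\ii x_1},e^{\ii x_2},e^{\ii x_3})$ embeds $\T^3$ in $\C^3$ and satisfies $\Delta Z+Z=0$.

Let $\chi\in C_c^\infty((\C\setminus\{0\})^3)$ be equal to $1$ on $Z(\T^3)$, and let $\arg z\in\T^3$ be the vector of arguments of $z$. For $\mathbf u=(z,u)\in\C^3\times\R^7$ consider
\begin{align*}
z_t&=\Delta z+(1+\kappa)\chi(z)z-\kappa z,\\
u_t&=\Delta u+\chi(z)\big[f(\arg z,u)+\kappa u\big]-\kappa u .
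\end{align*}
The nonlinearity is smooth, globally Lipschitz and dissipative. If $u(t)$ is a bounded global solution of \eqref{eq:RD}, then $(Z,u(t))$ is a bounded global solution of this system. So its attractor contains $\{Z\}\times\A$, which is isometric to $\A$. The conclusion follows from property 2.
\end{proof}

\begin{remark}
We have not decided the case $2L=\Gamma(\Omega)$. The construction says nothing about scalar equations, about Dirichlet conditions, or about analytic or generic nonlinearities. We do not claim that seven is the least possible number of equations.
\end{remark}

\appendix
\section{Technical results}\label{app}

\subsection{End of the proof of Proposition \ref{prop:ladder}}\label{app:smooth}

Write \eqref{eq:xi} as $\xi_t=-A\xi+\mathcal V(t)\xi$. All derivatives of $s(t)$ of positive order are bounded, and so are all derivatives of $W$. For each $s$, the function $W(\cdot,s)$ has compact support in $\Omega$. By (E1), the operator $\mathcal V(t)$ and each of its time derivatives are bounded on $X^k$, uniformly in $t$, for every integer $k\geqslant0$.

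Since $\xi(t)$ is a multiple of $E_0$ for $t\leqslant0$, it follows that $\xi$ is a smooth function of $t$ with values in every $X^k$. For $0<\tau\leqslant1$, the norm of $e^{-\tau A}\colon X^k\to X^{k+1}$ is at most $C\tau^{-1/2}$. The variation of constants formula on $[t-1,t]$ then gives
$$
\|\xi(t)\|_{k+1}\leqslant C_k\sup_{t-1\leqslant\tau\leqslant t}\|\xi(\tau)\|_k .
$$
Induction on $k$, starting from the case $\beta=0$, proves (e). Differentiating the equation in $t$ and using (E1), we obtain
\begin{equation}\label{eq:Ck}
\|\partial_t^i\xi(t)\|_{C^k(\overline\Omega)}\leqslant C_{i,k,\lambda}\,e^{-\lambda t}\quad\hbox{for all } t\geqslant0,\ i,k\geqslant0,\ \lambda>0 .
\end{equation}

For (f), note that $\partial_s=\sigma^{-1}\partial_t$. By induction, $\partial_s^n=\sigma^{-2n}\sum_{i\leqslant n}\Pi_{n,i}\,\partial_t^i$, where each $\Pi_{n,i}$ is a polynomial in $\sigma$ and its derivatives, and so is bounded. Also $\frac{d}{dt}\log\sigma(s(t))=\sigma'(s(t))$ is bounded, so that
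$$
\sigma(s(t))^{-1}\leqslant Ce^{Ct}\quad\hbox{for } t\geqslant0 .
$$
Together with \eqref{eq:Ck}, this shows that every derivative of $\tilde\xi$ is $O(e^{-\lambda t(s)})$ as $s\to\infty$, for every $\lambda$. Since $\sigma\leqslant1$, we have $t(s)\geqslant s$ for $s\geqslant0$. On $[-4,0]$ the function $\tilde\xi$ is smooth, by (d). This proves (f). \qed

\subsection{Proof of Lemma \ref{lem:ext}}\label{app:ext}

If $\Theta(s,\nu)=\Theta(s',\nu')$, then $s'-s\in2\pi\Z$ and $e^{s'-s}=(1+\nu')/(1+\nu)\in(\frac13,3)$. Hence $(s,\nu)=(s',\nu')$. Locally, the inverse of $\Theta$ is given by
$$
s=\arg y,\qquad\nu=e^s(|y|-1)-1 .
$$
So $\Theta$ is a diffeomorphism onto an open set. In the region $s\geqslant-4$, each derivative of positive order of $s$ with respect to $y$ is bounded, and each such derivative of $\nu$ is $O(e^s)$.

Take a smooth function $\chi_1(s)$ that vanishes for $s\leqslant-4$ and equals $1$ for $s\geqslant-\frac72$. Take a smooth function $\chi_2(\nu)$, supported in $[-\frac14,\frac14]$ and equal to $1$ near $0$. Define
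$$
\widehat g(x,\Theta(s,\nu))=\chi_1(s)\chi_2(\nu)g(x,s),
$$
and $\widehat g(x,y)=0$ for $y\notin\mathcal T$. Item (a) is clear, and $\widehat g$ is smooth away from the circle $|y|=1$. At $y=\Theta(s,\nu)$, the chain rule bounds the derivatives of $\widehat g$ of order at most $k$ by
$$
C_ke^{ks}\max_{i\leqslant k}|D^ig(x,s)|\leqslant C_k\min\big\{\rd{g}_k,\ e^{-s}\rd{g}_{k+1}\big\}.
$$
On $\mathcal T$ we have $e^{-s}\leqslant2(|y|-1)$. So all derivatives of $\widehat g$ tend to zero, uniformly in $x$, as $y$ approaches the circle. Therefore $\widehat g$ is smooth everywhere, and (b) holds. \qed

\begin{thebibliography}{99}

\bibitem{Aro} N. Aronszajn, \emph{A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order}, J. Math. Pures Appl. \textbf{36} (1957), 235--249.

\bibitem{BCCP} M. C. Bortolan, C. A. E. N. Cardoso, A. N. Carvalho and L. Pires, \emph{Lipschitz perturbations of Morse-Smale semigroups}, arXiv preprint (2017); J. Differential Equations \textbf{269} (2020).

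\bibitem{EKZ} A. Eden, V. Kalantarov and S. Zelik, \emph{Counterexamples to regularity of Ma\~n\'e projections in the theory of attractors}, Russian Math. Surveys \textbf{68} (2013), 199--226.

\bibitem{FST} C. Foias, G. R. Sell and R. Temam, \emph{Inertial manifolds for nonlinear evolutionary equations}, J. Differential Equations \textbf{73} (1988), 309--353.

\bibitem{Hale} J. K. Hale, \emph{Asymptotic Behavior of Dissipative Systems}, Amer. Math. Soc., 1988.

\bibitem{Henry} D. Henry, \emph{Geometric Theory of Semilinear Parabolic Equations}, Lecture Notes in Math. 840, Springer, 1981.

\bibitem{Kos} A. Kostianko, \emph{Bi-Lipschitz Man\'e projectors and finite-dimensional reduction for complex Ginzburg-Landau equation}, Proc. R. Soc. A \textbf{476} (2020).

\bibitem{KZ} A. Kostianko and S. Zelik, \emph{Inertial manifolds for 1D reaction-diffusion-advection systems. Part II: periodic boundary conditions}, Commun. Pure Appl. Anal. \textbf{17} (2018), 285--317.

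\bibitem{MPS} J. Mallet-Paret and G. R. Sell, \emph{Inertial manifolds for reaction diffusion equations in higher space dimensions}, J. Amer. Math. Soc. \textbf{1} (1988), 805--866.

\bibitem{MSS} J. Mallet-Paret, G. R. Sell and Z. Shao, \emph{Obstructions to the existence of normally hyperbolic inertial manifolds}, Indiana Univ. Math. J. \textbf{42} (1993), 1027--1055.

\bibitem{Mes} V. Z. Meshkov, \emph{On the possible rate of decay at infinity of solutions of second order partial differential equations}, Math. USSR-Sb. \textbf{72} (1992), 343--361.

\bibitem{Mik} M. Miklav\v{c}i\v{c}, \emph{A sharp condition for existence of an inertial manifold}, J. Dynam. Differential Equations \textbf{3} (1991), 437--456.

\bibitem{PdM} J. Palis and W. de Melo, \emph{Geometric Theory of Dynamical Systems}, Springer, 1982.

\bibitem{Rob} J. C. Robinson, \emph{Infinite-Dimensional Dynamical Systems}, Cambridge Univ. Press, 2001.

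\bibitem{Rom94} A. V. Romanov, \emph{Sharp estimates of the dimension of inertial manifolds for nonlinear parabolic equations}, Russian Acad. Sci. Izv. Math. \textbf{43} (1994), 31--47.

\bibitem{Rom00} A. V. Romanov, \emph{Three counterexamples in the theory of inertial manifolds}, Math. Notes \textbf{68} (2000), 378--385.

\bibitem{Rom16} A. V. Romanov, \emph{On the hyperbolicity properties of inertial manifolds of reaction-diffusion equations}, Dyn. Partial Differ. Equ. \textbf{13} (2016), 263--272.

\bibitem{Temam} R. Temam, \emph{Infinite-Dimensional Dynamical Systems in Mechanics and Physics}, 2nd ed., Springer, 1997.

\bibitem{Z14} S. Zelik, \emph{Inertial manifolds and finite-dimensional reduction for dissipative PDEs}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{144} (2014), 1245--1327.

\bibitem{Z23} S. Zelik, \emph{Attractors. Then and now}, Russian Math. Surveys \textbf{78} (2023), 635--777.

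\end{thebibliography}

\end{document}
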